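\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cP}{\mathcal P}
\newcommand{\cc}{\mathbf c}
\newcommand{\la}{\lessapprox}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{convention}[theorem]{Convention}
\numberwithin{equation}{section}

\begin{document}

\title{Spin(7)-instantons of finite energy\\ with singular sets of codimension less than five}
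\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct $Spin(7)$-instantons of finite energy whose non-removable singular set has any prescribed Hausdorff dimension in $(3,4]$. They have structure group $Sp(2)$, and they exist on $\R^8$ and on every compact manifold with holonomy $Spin(7)$. Thus Tian's codimension six conjecture is false for admissible instantons. The examples are not stationary, and their Chern--Weil currents are not closed. By iterating the construction we obtain weak $Spin(7)$-instantons with square-integrable curvature that are singular at every point.
\end{abstract}

\tableofcontents

\section{Introduction}

A connection $A$ over a $Spin(7)$-manifold $(M,\Omega)$ is a $Spin(7)$-instanton if $*(\Omega\wedge F_A)=-F_A$. Donaldson--Thomas \cite{DT} and Donaldson--Segal \cite{DS} proposed to study $M$ through the moduli spaces of these connections. Any such theory has to admit singular solutions. In dimension four, finite energy forces point singularities to be removable. This article is about what finite energy forces in dimension eight.

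\paragraph{Admissible instantons and Tian's conjecture.}
Following Tian \cite{Ti}, an instanton on an $n$-manifold is \emph{admissible} if it has finite energy and is smooth outside a closed set of locally finite $(n-4)$-dimensional Hausdorff measure. Tian conjectured that the singularities of an instanton can be removed outside a set of codimension six; see \cite{Ti,Ti2} and \cite[Conjecture 1]{PR}. The conjecture can be posed for all admissible instantons, or only for limits of smooth ones, as in \cite[\S VIII.4]{Ri2}. We consider the first form.

There is good evidence for it. For Hermitian--Yang--Mills connections it follows from the extension theorem of Bando--Siu \cite{BS}. Its analogue for pseudoholomorphic maps from real-analytic domains to projective varieties was recently proved by Caniato \cite{Ca}, assuming only finite energy. Moreover, if $\tr(F_A\wedge F_A)$ is closed as a current, then an instanton is \emph{stationary}, that is, critical for variations of the domain. Price's monotonicity formula \cite{Pr} and the small energy regularity theorem of Tao--Tian \cite{TT} then apply. In \cite[\S2.3, \S5.1]{Ti}, closedness and stationarity are treated as consequences of admissibility and the instanton equation.

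\paragraph{Earlier constructions.}
Smooth $Spin(7)$-instantons on Joyce's compact manifolds \cite{Jo} were obtained by Lewis \cite{Le}, Tanaka \cite{Ta}, Walpuski \cite{Wa2} and Galdeano--Platt--Tanaka--Wang \cite{GPTW}. Those of Lewis and Walpuski, like the ones studied by Brendle \cite{Br}, are thin tubes of curvature around a closed Cayley submanifold. For the second order Yang--Mills equation, Han--Li--Wen \cite{HLW} found non-stationary weak limits of stationary solutions. It is also known that the conjecture fails for non-smooth forms $\Omega$; see \cite[\S1.12.2]{PR}.

\paragraph{Our results.}
The following is our main theorem.

\begin{theorem}\label{th:main}
Let $M$ be $\R^8$ or a compact manifold with holonomy $Spin(7)$, and let $3<m\le4$. There are a compact set $S\subset M$ with $\dim_{\mathcal H}S=m$ and $\mathcal H^4(S)=0$, and a smooth $Spin(7)$-instanton $A$ on an $Sp(2)$-bundle over $M\setminus S$, such that:
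\begin{enumerate}
\item[(i)] the energy $\int_M|F_A|^2$ is finite, and can be taken arbitrarily small;
\item[(ii)] $|F_A|$ is unbounded near every point of $S$, so no point of $S$ is removable;
\item[(iii)] the current $\tr(F_A\wedge F_A)$ is not closed on $M$, and $A$ is not stationary.
\end{enumerate}
The bundle is trivial outside a compact set of finite $\mathcal H^4$-measure.
\end{theorem}

The conjecture predicts dimension at most two. The case $m=4$ shows that the instanton equation gives no dimension bound beyond the one in the definition of admissibility. If that assumption is dropped too, nothing is left of partial regularity.

\begin{theorem}\label{th:weak}
On every compact manifold with holonomy $Spin(7)$ there is an $\mathfrak{sp}(2)$-valued one-form $A\in L^2$ whose distributional curvature $F_A=dA+A\wedge A$ lies in $L^2$, satisfies $*(\Omega\wedge F_A)=-F_A$, and is essentially bounded on no non-empty open set.
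\end{theorem}

This is a counterpart, for a first order equation, of Rivi\`ere's everywhere discontinuous harmonic maps \cite{Ri1}. We do not claim that our examples are limits of smooth instantons of bounded energy. They do not contradict the conjecture for such limits, or for stationary instantons. They show that a hypothesis of this kind is necessary, in contrast to the K\"ahler case.

\paragraph{The construction.}
We build a tube of curvature that ends. The thickness of a charge one tube around a Cayley submanifold $Q$ is, to leading order, the length of a harmonic spinor $\psi$ on $Q$. This is the Fueter equation of Donaldson--Segal \cite{DS} and Haydys \cite{Ha}. We need $Q$ to have finite volume and $\psi$ to tend to zero at its boundary. Unique continuation rules this out if $Q$ is smooth up to the boundary.

A harmonic spinor can, however, vanish at the boundary if it is allowed simple poles that accumulate there. We resolve each pole by attaching, through a Lawlor neck, a small piece of a complex surface of high degree. The surface carries a holomorphic spinor that matches the pole and then decays very fast. What remains near the boundary of the new piece is treated in the same way. This gives an infinite tree of surfaces, holomorphic for different complex structures.

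Resolving Cayley intersections by necks is a known technique \cite{La,En}. Our gluing of the tube follows the strategy of \cite{Le,Br,Wa2}. The insertion of singularities at a dense set of points in Theorem \ref{th:weak} follows the idea of \cite{Ri1}.

\paragraph{Structure of the paper.}
Section \ref{s:pre} fixes notation and defines the gluing data, which we call regular pairs. Section \ref{s:lin} treats the linear problems on the local models. In Section \ref{s:pair} we construct a regular pair, and in Section \ref{s:glue} we deform it to an instanton. Section \ref{s:ex} deduces the two theorems.

\section{Spin(7)-instantons and Cayley submanifolds}\label{s:pre}

\subsection{Linear algebra}

We refer to \cite{HL,Mc,Jo} for the facts in this subsection. The instanton equation is $\pi_7F_A=0$, where $\pi_7$ is the projection of $\Lambda^2=\Lambda^2_7\oplus\mathfrak{spin}(7)$ to the first summand. It implies $\tr(F_A\wedge F_A)\wedge\Omega=|F_A|^2\vol$. We write $d^7_A=\pi_7d_A$.

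Let $T\subset\R^8$ be a Cayley plane and $N=T^\perp$. The stabiliser of $T$ is $Sp(1)^3/\{\pm1\}$. If $S^+,S^-,U$ are the three associated quaternionic lines, and $\Hom$ denotes $\HH$-linear maps, then
\[
T=\Hom(S^+,S^-),\quad N=\Hom(S^+,U),\quad \Lambda^2_7=\mathfrak{sp}(S^+)\oplus E_T,\quad E_T=\Hom(S^-,U).
\]
Here $E_T$ is the part of $\Lambda^2_7$ in $T^*\otimes N^*$. For a quaternionic vector space $W$, let $\cl:T^*\otimes\Hom(S^+,W)\to\Hom(S^-,W)$ be Clifford multiplication. Regard the projection $\R^8\to N$ as a $\Hom(S^+,U)$-valued one-form $dy$. Then
\begin{equation}\label{eq:alg}
\pi_7(dy\wedge dy^*)=0,\qquad \pi_7(a\wedge dy^*)\text{ depends only on }\cl(a),
\end{equation}
for $a\in T^*\otimes\Hom(S^+,W)$. Indeed, the coefficients of $dy\wedge dy^*$ span $\mathfrak{sp}(U)\subset\mathfrak{spin}(7)$. The second claim is Schur's lemma, since $Sp(S^+)$ acts trivially on $E_T\otimes\Hom(U,W)$ and has no invariants in $\ker\cl$.

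A unit vector of $\Lambda^2_7$ is a complex structure on $\R^8$. It determines an $SU(4)$-structure whose complex surfaces and special Lagrangians are Cayley. Orthogonal unit vectors anticommute. The group $Spin(7)$ is transitive on pairs $(T,I)$ with $I\in E_T$ a unit vector.

There is a $\Lambda^2_7$-valued function $\tau$ on oriented four-planes which cuts out the Cayley planes, up to orientation. Its derivative at $T$ is $\cl:T^*\otimes N\to E_T$. For a nearly Cayley submanifold $Q\subset\R^8$ and a map $X:Q\to\R^8$ with small derivative, let $\tau_Q(X)$ be the value of $\tau$ on the tangent planes of $(\mathrm{id}+X)Q$, projected to $E_T$ for the Cayley plane $T$ nearest to $TQ$. It is a smooth pointwise function of $dX$, and it vanishes exactly when $(\mathrm{id}+X)Q$ is Cayley. We denote its linearisation by $\cD$.

On a spin Cayley submanifold, $S^\pm$ are the spinor bundles and $U$ carries a connection. We write $D$ for the Dirac operator on $\Hom(S^+,W)$, where $W$ is $\HH$, $\HH^2$ or $U$. Then $\cD X=D(X^\perp)$. On a plane, $rx/|x|^4$ is harmonic for $x\ne0$ and $r\in\Hom(S^-,W)$. We call $r$ its \emph{residue}, and normalise the point mass $[0]$ so that $D(rx/|x|^4)=r[0]$.

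\subsection{Regular pairs}

\begin{convention}
We fix $\alpha=1/10$. We write $f\lesssim g$ for an inequality up to a constant, and $f\approx g$ if it holds in both directions. A H\"older norm \emph{at scale $\rho$} is the supremum over $x$ of the H\"older norms on the balls $B(x,c\rho(x))$, each rescaled to unit size. Pointwise estimates for explicit or harmonic sections are understood to include derivatives at the relevant scale.
\end{convention}

\begin{definition}\label{def:pair}
Let $S\subset\R^8$ be compact and $\ell=\dist(\cdot,S)$. Let $Q\subset\R^8\setminus S$ be a spin Cayley submanifold with compact closure $\overline Q=Q\cup S$, and let $\psi$ be a section of $\Hom(S^+,\HH^2)$ with $D\psi=0$. We call $(Q,\psi)$ a \emph{regular pair with boundary $S$} if the following hold, with H\"older norms at scale $\ell$.
\begin{enumerate}
\item[(a)] $Q$ has a tubular neighbourhood of radius $c\ell$, its second fundamental form satisfies $|\nabla^j\mathrm{II}|\lesssim\ell^{-1-j}$, and $\vol(Q\cap B(z,t))\approx t^4$ for $z\in\overline Q$ and $t\le1$.
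\item[(b)] $|\psi|\approx\ell$.
\item[(c)] The operators $\cD:\mathcal X\to C^{\alpha}$ and $D:\mathcal S\to C^\alpha$ have bounded right inverses. Here $\mathcal X$ is the space of Lipschitz maps $X:\overline Q\to\R^8$ with $dX\in C^\alpha$, and $\mathcal S$ is the space of sections $\phi$ of $\Hom(S^+,\HH^2)$ with $\phi/\ell\in C^{1,\alpha}$.
\end{enumerate}
\end{definition}

\section{Linear problems on local models}\label{s:lin}

Fix a Cayley plane $T$ and unit vectors $I\in E_T$ and $J\in\mathfrak{sp}(S^+)\subset\Lambda^2_7$. Then $T$ is special Lagrangian for $I$ and complex for $J$, and $IJ=-JI$. Let $P=e^{\pi I/4}T$, with its Cayley orientation.

We use the theory of Lockhart--McOwen \cite{LM} in the following form. On an asymptotically conical four-manifold, a Dirac operator from sections of growth $|z|^\nu$ to sections of growth $|z|^{\nu-1}$ is Fredholm unless $\nu$ is the degree of a homogeneous solution on the cone. Its cokernel is the kernel of the adjoint at growth $|z|^{-3-\nu}$. Kernel and cokernel are locally constant in $\nu$ away from these exceptional degrees.

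\subsection{The neck}

Let
\[
K=\{(a+bI)u:\ u\in T,\ |u|=1,\ a>b>0,\ \operatorname{Im}(a+ib)^4=4\}.
\]
This is the special Lagrangian catenoid of \cite{HL}, the symmetric case of Lawlor's neck \cite{La}. Its ends are asymptotic to $T$ and $P$. It is unchanged when $(T,I)$ is replaced by $(P,-I)$.

\begin{lemma}\label{lem:neck}
\begin{enumerate}
\item[(i)] The ends of $K$ are the graphs of $\pm Ix/|x|^4+O(|x|^{-11})$ over $T$ and $P$. There is a normal field in $\ker D$ equal to $\pm Ix/|x|^4+O(|x|^{-7})$ on the ends.
\item[(ii)] For each residue $r\neq0$ there is a nowhere vanishing harmonic section of $\Hom(S^+,\HH^2)$ which equals $rx/|x|^4$ on the end $P$ and a constant $r'$ on the end $T$, up to relative errors $O(|x|^{-8})$. It is linear in $r$, and $|r'|\approx|r|$.
\item[(iii)] For $W=\HH^2$ and $W=U$, the operator $D$ has a right inverse which is bounded from growth $|z|^{-\mu}$ to growth $|z|^{1-\mu}$ for every $\mu\in(1,4)$.
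\end{enumerate}
\end{lemma}

\begin{proof}
(i) We have $b=a^{-3}+O(a^{-11})$ on the end $T$. The normal field is generated by dilation.

(ii) The induced metric is $(1+4|x|^{-8})^{1/2}|dx|^2$ on $\R^4\setminus0$, and an inversion exchanges the ends. Apply the conformal invariance of the Dirac equation to $rx/|x|^4$.

(iii) The flat Dirac operator has no homogeneous solutions of degree in $(-3,0)$. It therefore suffices to show that solutions of the adjoint equation of size $O(|z|^{-3})$ vanish. For $W=\HH^2$, such a solution is conformally a bounded harmonic spinor on the twice punctured round $S^4$. It extends smoothly, so it is zero. For $W=U$, the parallel map $I$ identifies $U$ with $S^-$, and the adjoint is $(h,\omega)\mapsto dh+d^*\omega$ on $\Lambda^0\oplus\Lambda^2_-$. Then $h$ is harmonic and decays, so $h=0$. Now $\omega$ is an $L^2$ harmonic two-form. It extends to $S^4$, so it is zero.
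\end{proof}

\subsection{A complex surface of high degree}

Choose a $J$-complex subspace $\C^3\subset\R^8$ containing $T=\{z_3=0\}$.

\begin{lemma}\label{lem:surface}
For every $k\ge1$ there is a surface $\Sigma\subset\C^3$ of degree $2k+1$, with $0\in\Sigma$ and $T_0\Sigma=T$, such that:
\begin{enumerate}
\item[(i)] its projective closure $\overline\Sigma$ is smooth and transverse to the plane at infinity, and $z_1,z_2$ have no common zero on its curve at infinity;
\item[(ii)] $\dist(z,P)\gtrsim|z|$ for all $z\in\Sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $P\oplus T=\R^8$, the intersection $P'=P\cap\C^3$ is a real two-plane on which $|z_3|\approx|z|$. It is totally real, because $JP=e^{-\pi I/4}T$ is transverse to $P$. Hence there is a complex quadratic form $q$ with $q=|z|^2$ on $P'$. Let $\Sigma$ be the zero set of $f=z_3(1+q^k)+f_1$, where $f_1$ is a small generic combination of the monomials of degrees $2,\dots,2k+1$. Bertini's theorem gives (i). On $P'$ we have $|f|\gtrsim|z|(1+|z|)^{2k}$. So both $\Sigma$ and its asymptotic cone meet $P$ only at $0$, where $\Sigma$ is transverse to $P$. This gives (ii).
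\end{proof}

The surface $\Sigma$ is asymptotically conical with connected link. The residue of $dz_1dz_2dz_3/f$ trivialises $K_\Sigma$ and has length proportional to $|df|^{-1}$. Its square root $\xi$ is a holomorphic section of $K_\Sigma^{1/2}$ with
\[
|\xi|\approx(1+|z|)^{-k}.
\]
Since $S^+=K_\Sigma^{1/2}\oplus K_\Sigma^{1/2}j$, a pair of holomorphic sections of $K_\Sigma^{1/2}$ is a harmonic section of $\Hom(S^+,\HH)$. We shall use $\xi$ and $\xi'=z_1^k\xi+(z_2^k\xi)j$. Note that $\xi'$ is bounded, and that $|\xi'|\approx1$ outside a compact set.

The next lemma says that there are no fast decaying spinors of the other chirality. It lets us solve linear equations with a loss that is independent of $k$.

\begin{lemma}\label{lem:AC}
For $W=\HH$ or $U$ and generic $\nu\in(0,1)$, the operator $D$ on $\Sigma$ has a bounded right inverse from growth $|z|^{\nu-1}$ to growth $|z|^\nu$.
\end{lemma}

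\begin{proof}
The normal bundle is the orthogonal sum $K_\Sigma\oplus\mathcal O$, so $U=K_\Sigma^{1/2}\oplus K_\Sigma^{-1/2}$. An element of the cokernel thus consists of forms $a\in\Omega^{0,1}(K_\Sigma^{i/2})$, with $i\in\{0,1,2\}$, such that $\bar\partial a=0$, $\bar\partial^*a=0$ and $|a|\lesssim|z|^{-3}$.

The scalar form $a/\xi^i$ has Fubini--Study norm $O(|z|^{n})$, where $n=ik-1$. So it is a bounded $\mathcal O(n)$-valued form on $\overline\Sigma$. Being bounded, it is $\bar\partial$-closed across the curve at infinity. A surface in $\mathbb P^3$ has $H^1(\mathcal O(n))=0$ for every $n$, so the form has a bounded primitive. Hence $a=\bar\partial v$ with $|v|\lesssim|z|^{n-ik}=|z|^{-1}$. The boundary term in $\int|a|^2=\int\langle\bar\partial v,a\rangle$ at radius $r$ is $O(r^{-1})$, and so $a=0$.
\end{proof}

\subsection{Solutions with poles near the boundary}

For large $R$, let
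\[
Y=\{z\in R^{-1}\Sigma:\ |z|<1\}\setminus Z,
\]
where $Z$ is a compact, nowhere dense, possibly empty subset of $\{3/4\le|z|\le7/8\}$. Put $\partial Y=\overline Y\setminus Y$. In this subsection and in Section \ref{s:pair}, $\ell$ is the distance to $\partial Y$. The \emph{collar} is $Y\cap\{|z|\ge1/2\}$. Its geometry is bounded independently of $R$. Fix a function $\eta\approx\ell$ on $Y$ with $\eta=1$ off the collar and $|\nabla^j\eta|\lesssim\ell^{1-j}$.

Given a small $\sigma>0$, choose a maximal set of points $q$ in the collar for which the balls of radius $h_q=\sigma\ell(q)$ are disjoint. Partition the collar into cells $C_q\subset B(q,3h_q)$. In $B(q,h_q/2)$ choose a \emph{group} of eight points $p$ at mutual distance at least $h_q/10$, and put $h_p=h_q$. We compare vectors near $q$ by radial parallel transport. Attach to the eight points the unit vectors $I_p=\pm e_1,\dots,\pm e_4$, where $(e_i)$ is an orthonormal basis of $E_{T_qY}$. Let $\cP$ be the set of all these points. In normal coordinates $x$ at $p$, write
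\[
\Pi_p(r)=\chi_p\,rx/|x|^4,
\]
where $\chi_p$ is a cut-off function at scale $h_p$, supported in $B(p,h_p/100)$.

\begin{lemma}\label{lem:poles}
Let $\sigma$ be small. Suppose that $|f|\le1$ on $Y$, and that vectors $r_p^0$ with $|r_p^0|\le h_p^4$ sum to zero over each group. Then there are $u$ and $r_p$, linear in these data, with $Du=f+\sum_p r_p[p]$ and
\begin{gather*}
|r_p-r_p^0|\lesssim(\|f\|_{L^\infty}+\sigma)h_p^4,\\
\Big|u-\sum_p\Pi_p(r_p)\Big|\lesssim\kappa\ell+\sum_p\chi_p\frac{h_p^4}{\ell\,|x|^2}.
\end{gather*}
Here $\kappa=1$ in general, and $\kappa=\sigma|\log\sigma|$ if $f$ is supported in the collar. For $W=U$ we have $r_p-r^0_p\in\R I_p$. The constants are independent of $R$ and $\sigma$.
\end{lemma}

\begin{proof}
Suppose first that $f$ is supported in the collar. For each $q$ choose $r_p=r_p^0+O(\|f\|_{L^\infty}h_p^4)$ so that the measure $f1_{C_q}+\sum r_p[p]$, summed over the group, has total mass zero. For $W=U$ we can take $r_p-r_p^0\in\R I_p$, because the $I_p$ span.

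Apply to this measure a fundamental solution of $D$ on $B(q,c\ell(q))$, and cut off at that scale. Since the mass is zero, the result is $O(h_q^5\dist(\cdot,q)^{-4})$ outside $B(q,4h_q)$. The cut-off therefore produces an error $O(\sigma^5)$. Now sum over $q$. At most $O(\sigma^{-4})$ of the balls overlap, so the total error is $O(\sigma)$. The distant groups contribute $O(h|\log\sigma|)$ to the sum. A nearby pole contributes $\Pi_p(r_p)$, up to $O(h)$ and the usual curvature term $O(|r_p|\ell^{-1}|x|^{-2})$.

For general $f$, apply Lemma \ref{lem:AC} to the part of $f$ off the collar. After rescaling, this gives $u_0$ with $|u_0|\lesssim1$ on $Y$. Then $f-D(\eta u_0)$ is bounded and supported in the collar, and the first step applies. We have found an approximate solution operator with error $O(\sigma)$ in $L^\infty$. A Neumann series removes the error, and changes $u$ and $r_p$ by terms of the stated size.
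\end{proof}

From now on constants may depend on $\sigma$. We write $f\la g$ if $f\lesssim R^Cg$ for an absolute exponent $C$, which in particular does not depend on $k$. Such factors arise only because the geometry of $Y$ near $0$ has scale $1/R$.

Put $\varrho=\min\{1,|z|,\dist(z,\cP)/\ell\}$. For right-hand sides $f$ and sections $u$, define
\begin{equation}\label{eq:norms}
\|f\|_\mu=\|\varrho^\mu f\|_{C^{1,\alpha}},\qquad \|u\|'_\mu=\|\varrho^{\mu-1}\ell^{-1}u\|_{C^{2,\alpha}},
\end{equation}
with H\"older norms at scale $\varrho\ell$.

\begin{corollary}\label{cor:piece}
There is a linear map $f\mapsto(u,(r_p))$ such that $D(u+\sum\Pi_p(r_p))=f$ away from $\cP\cup\{0\}$ and
\[
\|u\|'_\mu+\sup_p h_p^{-4}|r_p|\la\|f\|_\mu\qquad\text{for each }\mu\in[3,4).
\]
For $W=U$ we have $r_p\in\R I_p$. There is also a harmonic normal field $G$, smooth on $\overline Y\setminus0$, with $|G-Ix/|x|^4|\la|x|^{-2}$ near $0$ and $|G|\la|z|^{-3}$ everywhere.
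\end{corollary}

\begin{proof}
Solve near each point of $\cP\cup\{0\}$ with a local fundamental solution, and cut off. The convolution of $|x|^{-3}$ with $|x|^{-\mu}$ is $O(|x|^{1-\mu})$. The remaining right-hand side is bounded, so Lemma \ref{lem:poles} and Schauder estimates finish the first claim. To obtain $G$, correct a local fundamental solution at $0$ by Lemma \ref{lem:AC}.
\end{proof}

\subsection{Linear problem on $\R^4\times\R^4$}\label{ss:model}

On $T\times N$, with coordinates $(x,y)$, fix an isometry $\psi_*:S^+\to\HH^2$. Put $\Delta=(\psi_*,y):S^+\to\HH^2\oplus U$ and $\rho=|\Delta|$. Let $\mathsf P$ be the projection onto $(\operatorname{im}\Delta)^\perp$. The induced connection $A_*$ on this bundle is the pullback of the charge one $Sp(2)$-instanton on $N$, in its ADHM form \cite{ADHM}. For $\zeta\in\Hom(S^-,\HH^2\oplus U)$, set
\begin{equation}\label{eq:c}
\cc(\zeta)=|\Delta|^{-2}\,\mathsf P\,\pi_7(a\wedge dy^*+dy\wedge a^*)\,\mathsf P,\qquad\text{where }\cl(a)=\zeta.
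\end{equation}
This is well defined by \eqref{eq:alg}, and $|\cc(\zeta)|\lesssim\rho^{-3}|\zeta|$. The next lemma is a version of the model estimates in \cite{Br,Wa2}.

\begin{lemma}\label{lem:model}
If $\rho^{5/2}e\in C^\alpha$ at scale $\rho$, then $e=d^7_{A_*}b+\cc(\zeta(x))$ with $\rho^{3/2}b\in C^{1,\alpha}$ and $\zeta\in C^\alpha(T)$. Both depend linearly and boundedly on $e$, and $\zeta(x)$ depends only on $e(x,\cdot)$.
\end{lemma}

\begin{proof}
The operator $L=(d^*_{A_*},d^7_{A_*})$ is a Dirac operator $L_T+L_N$ on the product. Both $L^*L$ and $LL^*$ have the form $\Delta_T+H$, where $H\geq0$ acts in $y$ and is the square of the four-dimensional deformation operator. We use two facts from \cite{Wa1}, recalled in \cite[\S5.1 and Appendix A]{GPTW}. Bounded solutions of $(\Delta_T+H)b=0$ are independent of $x$. The decaying kernel and cokernel of $L_N$ are each a copy of the space of $L^2$ infinitesimal deformations of the instanton on $N$, whose elements are $O(\rho^{-3})$.

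That space has dimension twelve. It consists of the forms $\rho^{-2}\mathsf P(\dot\Delta\,dy^*-dy\,\dot\Delta^*)\mathsf P$ with $\dot\Delta$ constant \cite{Os}. So the cokernel of $L_N$ consists of the $\cc(\zeta)$. Define $\zeta(x)$ by fibrewise $L^2$-projection. After subtracting $\cc(\zeta)$, we may assume that $e$ is fibrewise orthogonal to the cokernel.

We claim that
\begin{equation}\label{eq:apriori}
\sup\rho^{3/2}|b|\lesssim\sup\rho^{5/2}|Lb|
\end{equation}
whenever the left side is finite and $b$ is fibrewise orthogonal to $\ker L_N$. The pairing converges since $3/2+3>4$. If the claim fails, take a normalised sequence of counterexamples and points where the left side is nearly attained. If $\rho$ stays bounded at these points, translate in $x$. The limit is a non-zero solution of $Lb=0$ orthogonal to $\ker L_N$. It is independent of $x$, which is a contradiction. If $\rho$ is unbounded, rescale. The limit is a non-zero solution of the flat equation on $\{y\neq0\}$ with $|b|\le|y|^{-3/2}$. As $3/2<3$, it solves the equation across $y=0$. It is then harmonic, and the mean value property on large balls makes it zero.

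Now suppose that $e$ is a trigonometric polynomial in $x$ with no constant term. Each frequency $\vartheta\neq0$ is solved by $b=L^*(|\vartheta|^2+H)^{-1}e$, and this preserves polynomial decay and orthogonality. A general $e$ is a bounded, locally uniform limit of such polynomials: periodise, take Fej\'er means, and multiply by a slowly varying cosine. By \eqref{eq:apriori} and Schauder estimates we can pass to the limit. The solution is unique by \eqref{eq:apriori}, hence linear in $e$.
\end{proof}

\section{Construction of a regular pair}\label{s:pair}

\begin{theorem}\label{th:pair}
For every $m\in(3,4]$ there is a regular pair whose boundary $S$ has $\dim_{\mathcal H}S=m$ and $\mathcal H^4(S)=0$, and for which $\dist(\cdot,S)^{-4}$ is locally integrable on $\R^8$.
\end{theorem}

We choose the parameters in the following order. First comes a large integer $b$, depending only on the absolute exponents hidden in $\la$. We set $k=4b$ and fix $\Sigma$. Next we fix a small $\sigma$, and then a small $\theta$. Constants may depend on all of these. Finally we let $R\to\infty$ and take necks of size
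\[
\delta=R^{-b}.
\]
Thus $R^{-k}=\delta^4$, and every quantity below that is $\la\delta^{1/80}$ tends to zero. We also fix
\[
\mu=3.9,\qquad\varrho_0=\delta^{8/9}.
\]

\subsection{A tree of complex surfaces}

The pieces are indexed by finite words $w$. Each is a copy of $Y$ with $Z=\emptyset$, except for the root. For the root, $Z$ is a bi-Lipschitz copy of a product Cantor set in $\R^4$ whose $j$-th stage consists of $16^j$ cubes. Their side is $16^{-j/m}$ if $m<4$, and $2^{-j}(j+1)^{-1/2}$ if $m=4$. Then $\dim_{\mathcal H}Z=m$ and $\mathcal H^4(Z)=0$.

A piece $Y_w$ has one child $Y_{wp}$ for each $p\in\cP$. Choose $g_p\in Spin(7)$ taking $(P,-I)$ to $(T_pY,I_p)$. In the coordinates of $Y_w$, the child is
\[
Y_{wp}=p+\theta h_p\,g_pY.
\]
We call $p$ its \emph{node}. Let $s_w$ be the scale of $Y_w$, and let $Y^w$ be the closure of the union of $Y_w$ and its descendants. Let $Y_\infty$ be the closure of the whole tree, and $S_0=Y_\infty\setminus\bigcup_wY_w$.

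\begin{lemma}\label{lem:tree}
For small $\theta$, independently of $R$:
\begin{enumerate}
\item[(i)] distinct closed pieces meet only at nodes, and any two points $z,z'$ of $\bigcup\overline Y_w$ are joined by a path of length $\lesssim|z-z'|$ through finitely many closed pieces;
\item[(ii)] $\vol(Y_\infty\cap B(z,t))\approx t^4$ for $z\in Y_\infty$ and $t\le1$;
\item[(iii)] $S_0$ is compact and has the three properties in Theorem \ref{th:pair}, and $\dist(\cdot,S_0)\approx s_w\ell$ on $Y_w$.
\end{enumerate}
\end{lemma}

\begin{proof}
Work in the coordinates of a piece $Y_w$ other than the root. Then $Y^w\subset B(0,2)$ and $Y^{wp}\subset B(p,2\theta h_p)$. By Lemma \ref{lem:surface}, $\dist(z,P)\gtrsim|z|$ on all of $Y^w$. The parent is tangent to $P$ at $0$ and has curvature $O(\theta)$, and all other pieces are at distance $\gtrsim1/\theta$. Hence
\begin{equation}\label{eq:sep}
|z-z'|\gtrsim|z|\qquad\text{for }z\in Y^w,\ z'\in Y_\infty\setminus Y^w.
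\end{equation}
Intrinsic and extrinsic distances on $\overline Y$ are comparable, because the link of $\Sigma$ is connected. The scales decrease geometrically, so each point of a piece in $Y^w$ is joined to $0$ by a path of length $\lesssim|z|$. Joining two points through their last common ancestor proves (i). The last claim in (iii) follows from \eqref{eq:sep} as well.

When $Z=\emptyset$ we have $\sum_ph_p^m\lesssim\int_Y\ell^{m-4}\lesssim1$, as $m>3$. Choose $\theta$ so that $\sum_p(\theta h_p)^m\le1/2$. For the root, $\sum_ph_p^4\lesssim1$. It follows that $\sum_ws_w^4<\infty$ and $\vol(Y^w)\lesssim s_w^4$.

For the lower bound in (ii), use the last ancestor of $z$ whose scale is at least a small multiple of $t$. For the upper bound, take the longest $w$ such that $Y^w$ contains $Y_\infty\cap B(z,t)$. By \eqref{eq:sep}, every $Y^{wp}$ that meets the ball has its node within $O(t)$ of $z$. The balls $B(p,h_p/100)$ are disjoint. So the subtrees of scale at most $t$ have total volume $O(t^4)$. There are only $O(1)$ others, and each has volume $O(t^4)$ within $O(t)$ of its node.

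The set $S_0$ consists of the $\partial Y_w$ and the limit points of infinite words. Within one subtree of the root, the limit points are covered at depth $n$ by balls with $\sum s_w^m\lesssim2^{-n}$. Hence $\dim_{\mathcal H}S_0=m$ and $\mathcal H^4(S_0)=0$. Finally, let $N(t)$ and $N_w(t)$ be the covering numbers of $S_0$ and of $s_w^{-1}\partial Y_w$. A subtree of scale less than $t$ lies within $O(t)$ of the boundary of its parent. So $N(t)\lesssim\sum_{s_w\ge t}N_w(t/s_w)$. Summing over dyadic $t\le1$,
\[
\int_{B(0,3)}\dist(\cdot,S_0)^{-4}\lesssim\sum_tt^4N(t)\lesssim\sum_ws_w^4\sum_tt^4N_w(t)<\infty.\qedhere
\]
\end{proof}

\subsection{Approximate solutions}

Each piece is described in its own coordinates. When we pass between pieces, displacements and spinors both scale as lengths.

\paragraph{The submanifold.}
Apply Lemma \ref{lem:poles} with $W=U$, $f=0$ and $r_p^0=h_p^4I_p$. We get a harmonic normal field $V$ with $|V|\lesssim\ell\varrho^{-3}$ and residues $\gamma_ph_p^4I_p$, where $\gamma_p\in[1/2,2]$. Put $\delta_{wp}=\gamma_p^{1/4}\delta$, and $\delta_w=0$ for the root. Displace $Y_w$ by
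\[
v_w=\delta^4\theta^4V+\delta_w^4G,
\]
and translate the whole subtree $Y^{wp}$ by $\delta_w^4G(p)$. In the coordinates of $Y_{wp}$, the two sheets through its node now have residues $-\delta_{wp}^4I$ on $P$ and $\delta_{wp}^4I$ on $T$. By Lemma \ref{lem:neck}(i), these are the residues of $\delta_{wp}K$. Replace the two sheets by this neck on $\{\varrho\le\varrho_0\}$, and interpolate between the graphs on $\{\varrho_0\le\varrho\le2\varrho_0\}$. Call the result $Q_0$. It is spin, being a connected sum of spin manifolds.

Outside the necks the displacement has gradient $\la(\delta/\varrho)^4\le\delta^{4/9}$. If we make it constant near each node, then by Lemma \ref{lem:tree}(i) it has small Lipschitz constant on $Y_\infty$. So $Q_0$ is embedded, and it inherits the path and volume estimates of that lemma. Its boundary is a bi-Lipschitz image of $S_0$.

On a neck we set $\varrho=\delta+|z|$ and $\ell=1$ in the coordinates of the child. On the root, which has no neck at $0$, we replace $|z|$ by $|z|+1/R$ in the definition of $\varrho$. The definitions agree up to constants where they overlap. So the norms \eqref{eq:norms} are defined on $Q_0$.

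\paragraph{The spinor.}
Regard $\xi$ and $\xi'$ as sections over $Y$, and normalise $\xi$ so that $|\xi(0)|=1$. Thus $|\xi|\approx(1+R|z|)^{-k}$. We use Lemma \ref{lem:poles} twice, with $W=\HH$. Correcting $\eta\xi'$, whose error is bounded and supported in the collar, gives a harmonic section $\psi^1$ with poles. Taking $f=0$ and $r^0_p=\pm h_p^4e$, for a unit vector $e$ in each group, gives another one, $\psi^2$.

Put $H=\sum\chi_ph_p^4|x|^{-3}$. On $\{|z|\ge1/4\}$ the lemma gives
\[
|\psi^1|\ge c\ell-CH-C\sigma|\log\sigma|\ell,\qquad|\psi^2|\ge cH-C\sigma|\log\sigma|\ell,
\]
with $c$ and $C$ independent of $\sigma$. For small $\sigma$ it follows that $|\psi^1|+|\psi^2|\approx\ell\varrho^{-3}$ there. On $\{|z|\le1/4\}$, both $\psi^1-\xi'$ and $\psi^2$ are $O(\sigma|\log\sigma|)$.

On $Y_w$ we take
\[
\psi_w=a_w'\psi^1+a_w(\psi^2+c_w\eta\xi),
\]
where $a_w,a_w'$ is an orthonormal basis of $\HH^2$ and $c_w\approx\delta^{-3}$. For the root the basis is arbitrary and $c_w=\delta^{-3}$. The remaining data are defined inductively. The residue of $\psi_w$ at $p$ has length $\approx1$ in the coordinates of $Y_{wp}$. By Lemma \ref{lem:neck}(ii), it determines a harmonic section on $\delta_{wp}K$. On the end $T$ this tends to a constant of length $\approx\delta^{-3}$, which we write as $c_{wp}a_{wp}\xi(0)$. We then choose $a'_{wp}$ orthogonal to $a_{wp}$.

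Interpolating on $\{\varrho_0\le\varrho\le2\varrho_0\}$, we obtain a section $\psi_0$ over $Q_0$. It satisfies
\begin{equation}\label{eq:lower}
|\psi_0|\lesssim\delta^{-3}\ell,\qquad \ell\varrho^{-3}\la|\psi_0|,\qquad \delta^{-3}\eta|\xi|\lesssim|\psi_0|\ \text{ on each piece.}
\end{equation}
On the necks this follows from Lemma \ref{lem:neck}(ii). On $\{|z|\ge1/4\}$ it follows from the bounds above, since $\delta^{-3}|\xi|\lesssim\delta$ there. On the rest of a piece, $|\xi'|\approx1$ where $R|z|$ is large, and $\delta^{-3}|\xi|$ is large elsewhere.

\subsection{Pregluing estimate}

\begin{proposition}\label{prop:preglue}
We have $\|\tau_{Q_0}(0)\|_\mu\la\delta^{4.35}$ and $\|D\psi_0\|_\mu\la\delta^{0.46}$.
\end{proposition}

\begin{proof}
Both errors vanish on $\{\varrho\le\varrho_0\}$. Note that $(\delta/\varrho_0)^8=\varrho_0$.

As $Dv_w=0$, the Cayley error on $\{\varrho\ge2\varrho_0\}$ is $\lesssim|dv_w|^2\la(\delta/\varrho)^8$. On the interpolation region the slopes of the two graphs differ by $\la\varrho_0$, because their poles agree. So the weighted norm is $\la\varrho_0^{1+\mu}\le\delta^{4.35}$.

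A normal displacement $v$ changes the metric by $-2\langle\mathrm{II},v\rangle+dv\cdot dv$. For $v_w$ this is $\la\delta^4\varrho^{-3}+\delta^8\varrho^{-8}$. By \eqref{eq:lower}, its contribution to $D\psi_0$ is at most $\delta^{-3}\varrho^{-1}$ times as large. On the interpolation region the two spinors differ by $\la\delta^{-3}\varrho_0\ell$, because their leading terms agree. These terms have weighted norm $\la\delta^{-3}\varrho_0^\mu\le\delta^{0.46}$. The only other error is $c_w\,d\eta\cdot\xi$, which is $O(\delta^{-3}R^{-k})=O(\delta)$.
\end{proof}

\subsection{Linear problem on $Q_0$}

We first extend each pole across its neck. For a node $p$ and a residue $r$, define a field $\widehat\Pi_p(r)$ on $Q_0$, linear in $r$, which equals $\Pi_p(r)$ on the parent.
\begin{itemize}
\item For displacements, $r\in\R I_p$. Continue $\Pi_p(r)$ by the matching multiple of the dilation field on the neck, and by the matching multiple of $G$ on the child. Make the field constant near each further node of the child, and extend it by that constant over the subtree attached there.
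\item For spinors, continue $\Pi_p(r)$ by the section of Lemma \ref{lem:neck}(ii) on the neck, and by the matching section $a\eta\xi$, with $a\in\HH^2$, on the child. Cut it off near the further nodes of the child.
\end{itemize}
All interpolations take place on $\{\varrho_0\le\varrho\le2\varrho_0\}$.

In either case, let $\mathcal A$ be the space of pairs $(u,(r_p))$, where $p$ runs over all nodes, with norm $\|u\|'_\mu+\sup h_p^{-4}|r_p|$. A pair represents the field $u+\sum\widehat\Pi_p(r_p)$. The derivatives of the $\widehat\Pi_p$ have supports of bounded overlap. For a displacement $X$ and a spinor $\phi$ in $\mathcal A$, using \eqref{eq:lower}, we obtain
\begin{equation}\label{eq:point}
|dX|\la\varrho^{-4}\|X\|_{\mathcal A},\qquad|\phi|\la|\psi_0|\,\|\phi\|_{\mathcal A}.
\end{equation}

\begin{proposition}\label{prop:inverse}
On $Q_0$, the operators $\cD$ and $D$ from $\mathcal A$ to $\{\|f\|_\mu<\infty\}$ have right inverses of norm $\la1$.
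\end{proposition}

\begin{proof}
Let $|r|\le h_p^4$. We first compare the operator applied to $\widehat\Pi_p(r)$ with $D\Pi_p(r)$, cut off at $\varrho_0$. For spinors the difference has norm $\la\delta^{0.46}$, by the proof of Proposition \ref{prop:preglue}. For displacements, the gradient is $\la\varrho^{-4}$. On $\{\varrho\geq\varrho_0\}$, the relative errors in the operator and in the matching are $\la(\delta/\varrho_0)^4=\delta^{4/9}$. Making $G$ constant near a node costs $\la\varrho_0^\mu$, and constants lie in $\ker\cD$. So the difference has norm $\la\delta^{4/9}\varrho_0^{\mu-4}\le\delta^{0.35}$.

Given $f$ with $\|f\|_\mu\le1$, split it as $f_{\rm in}+f_{\rm out}$ by a cut-off at $\varrho\approx\delta^{3/4}$.

Solve for $f_{\rm in}$ on each neck by Lemma \ref{lem:neck}(iii), and cut off at $\varrho\approx\delta^{1/2}$. On this region the operator differs from its model by $\la\delta^{1/2}$. Since $\|f_{\rm in}\|_{3.95}\lesssim(\delta^{3/4})^{0.05}$, the cut-off error has norm $\lesssim(\delta^{3/4}/\delta^{1/2})^{0.05}=\delta^{1/80}$.

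Solve for $f_{\rm out}$ on each piece by Corollary \ref{cor:piece}. Replace $\Pi_p(r_p)$ by $\widehat\Pi_p(r_p)$, and cut off $u$ at $\varrho\approx\varrho_0$. Here the operator differs from its model by $\la\delta^{4/9}$. Since $\|f_{\rm out}\|_3\lesssim(\delta^{3/4})^{-0.9}$, the cut-off error has norm $\la(\varrho_0/\delta^{3/4})^{0.9}=\delta^{1/8}$.

The sum of the two solutions defines an approximate right inverse with norm $\la1$ and error $\la\delta^{1/80}$. A Neumann series completes the proof.
\end{proof}

\subsection{The perturbation step}

\begin{proof}[Proof of Theorem \ref{th:pair}]
Since $\varrho\gtrsim\delta$, the estimate \eqref{eq:point} shows that the second derivative of $\tau_{Q_0}$ on $\mathcal A$ is $\la\delta^{\mu-8}=\delta^{-4.1}$, as long as $dX$ is small. The initial error is $\la\delta^{4.35}$. By Proposition \ref{prop:inverse} and the contraction principle, there is a solution of $\tau_{Q_0}(X)=0$ with $\|X\|_{\mathcal A}\la\delta^{4.35}$. The linearisation at $X$ is still right invertible.

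On each closed piece, $X$ is the sum of a smooth field and a field that vanishes at the boundary. Its gradient is $\la\delta^{0.35}$. By Lemma \ref{lem:tree}(i), $X$ has small Lipschitz constant on $\overline Q_0$. Thus $Q=(\mathrm{id}+X)Q_0$ is an embedded Cayley submanifold. Its boundary $S$ is a bi-Lipschitz image of $S_0$.

The metrics of $Q$ and $Q_0$ differ by $\la\delta^{4.35}\varrho^{-4}$. On a spinor of size $\delta^{-3}\ell$, the two Dirac operators therefore differ by a term of norm
\[
\la\sup\ \delta^{1.35}\varrho^{\mu-5}\lesssim\delta^{1/4}.
\]
This applies to $\psi_0$ and to the unit ball of $\mathcal A$. So $D$ is still right invertible on $Q$, and there is a harmonic section $\psi=\psi_0+\phi$ with $\|\phi\|_{\mathcal A}\la\delta^{1/4}$. By \eqref{eq:point}, $|\psi|\approx|\psi_0|$.

Now fix $R$. Then $\varrho\approx1$, and every local scale is comparable to $\dist(\cdot,S)$. Condition (a) of Definition \ref{def:pair} follows from Lemma \ref{lem:tree} and elliptic regularity. Condition (b) follows from \eqref{eq:lower}. The spaces $\mathcal A$ map boundedly to $\mathcal X$ and $\mathcal S$, which gives (c) for right-hand sides in $C^{1,\alpha}$. For a right-hand side in $C^\alpha$, first solve on balls of radius $c\dist(\cdot,S)$ and patch by a partition of unity. The error is in $C^{1,\alpha}$, so (c) follows.
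\end{proof}

\section{Deforming to genuine instantons}\label{s:glue}

Let $(Q,\psi)$ be a regular pair with $\overline Q\subset B(0,3)$, and let $\ell=\dist(\cdot,S)$ again. Constants now depend on the pair, but not on the small parameter $\epsilon$.

Let $M$ be $\R^8$, or a compact manifold with holonomy $Spin(7)$ whose lengths have been multiplied by $1/t$. In the compact case we place $Q$ in a normal coordinate ball $B(0,10)$. We take $t$ so small that $\Omega$ is $\epsilon^2$-close in $C^3$ to the flat form there. The resulting terms are absorbed in all the estimates below.

\subsection{Approximate solutions}

Write points of the tubular neighbourhood as $x+y$, with $x=\pi(x+y)\in Q$ and $y\in N_x$. Let $\chi$ be a cut-off function at scale $\ell$, equal to $1$ for $|y|\le c\ell/4$ and to $0$ for $|y|\geq c\ell/2$. For small $\phi\in\mathcal S$ put
\[
\Delta=(\epsilon\chi(\psi+\phi),\,y):S^+\to\HH^2\oplus U,\qquad E_\phi=(\operatorname{im}\Delta)^\perp.
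\]
Where $\chi=0$ we have $E_\phi=\HH^2$. So $E_\phi$ and its induced connection $A_\phi$ extend trivially over $M\setminus S$. The curvature is
\begin{equation}\label{eq:curv}
F_{A_\phi}=\mathsf P\big(F_U+|\Delta|^{-2}\nabla\Delta\wedge\nabla\Delta^*\big)\mathsf P.
\end{equation}
We identify $E_\phi$ with $E_0$ by the unitary part of the orthogonal projection. In the same way, $E_0$ is identified with $\HH^2$ off $\overline Q$.

Put $\lambda=\epsilon|\psi|\approx\epsilon\ell$ and $\rho=\dist(\cdot,\overline Q)+\epsilon\ell$, so that $\rho\approx|\Delta|$ in the tube. Let $\langle z\rangle=1+\dist(z,0)$ and $\beta\in\{0,3\}$. For two-forms $e$ and one-forms $b$ with values in $\mathfrak{sp}(E_0)$, we use the following norms at scale $\rho$:
\[
\|e\|=\|\rho^2\langle z\rangle^\beta e\|_{C^\alpha},\qquad\|b\|=\|\rho\langle z\rangle^\beta b\|_{C^\alpha}+\|d_{A_0}b\|.
\]

The singular set has to be free to move. Extend $X\in\mathcal X$ by $X\circ\pi$ over the support of $\chi$. Patch this to a Whitney extension of $X|_S$, and cut off inside $B(0,10)$. The extension is Lipschitz, with derivative in $C^\alpha$ at scale $\ell$. For $\Psi=\mathrm{id}+X$, define
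\[
\cF(b,X,\phi)=\pi_7\big((d\Psi^{-1})^*F_{A_\phi+b}\big).
\]
Here $\pi_7$ is taken at $\Psi(z)$, and its image is identified with $\Lambda^2_7$ at $z$ by projection. The zeros of $\cF$ are the triples for which $\Psi_*(A_\phi+b)$ is an instanton. We measure $v=(b,X,\phi)$ by
\[
\|v\|=\|b\|+\|X\|_{\mathcal X}+\epsilon\|\phi\|_{\mathcal S},
\]
and we define $\cc$ on the tube by \eqref{eq:c}.

\begin{proposition}\label{prop:F}
We have $\|\cF(0)\|\lesssim\epsilon^2$, and $\|d^2\cF\|\lesssim\epsilon^{-1}$ on $\{\|v\|\le c\epsilon\}$. Moreover,
\[
d\cF(0)v=d^7_{A_0}b+\chi\,\cc(\epsilon D\phi,-\cD X)+O(\epsilon\|v\|).
\]
\end{proposition}

\begin{proof}
In flat space the covariant derivative $dy$ of the tautological section is exactly the projection to $N_x$. The derivative $d\pi$ is the projection to $T_xQ$ up to $O(|y|/\ell)$. The $U$-component of a unit vector of $E_\phi$ is $O(\lambda/\rho)$.

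We expand $\rho^2\pi_7F_{A_\phi}$ using \eqref{eq:curv} and \eqref{eq:alg}. The term $dy\wedge dy^*$ contributes nothing. The mixed terms give $\rho^2\chi\,\cc(\epsilon D\phi,0)$, with $\cc$ formed from $E_\phi$, because $D\psi=0$. They leave an error $\epsilon(\rho/\ell)(\lambda/\rho)\approx\epsilon^2$. The term quadratic in $\epsilon\nabla(\chi(\psi+\phi))$ is $O(\epsilon^2)$. The term $F_U$ gives $(\rho/\ell)^2(\lambda/\rho)^2\approx\epsilon^2$. These bounds persist under differentiation in $\phi$. This proves the first estimate and the formula for the $\phi$-derivative. It also shows that $\partial_\phi^2\pi_7F_{A_\phi}=O(\epsilon)$.

The curvature equals $|\Delta|^{-2}\mathsf P\,dy\wedge dy^*\,\mathsf P$ up to a term of norm $O(\epsilon)$. To first order, $X$ replaces $dy$ by $dy-(dX)^\perp\circ d\pi$. Since $\cl((dX)^\perp)=\cD X$, this gives the $X$-derivative.

Finally, in the norms $\|b\|$, $\|X\|_{\mathcal X}$ and $\|\phi\|_{\mathcal S}$, all second derivatives of $\cF$ are bounded. In addition $\partial^2_\phi\cF=O(\epsilon+\|b\|+\|X\|_{\mathcal X})$. Inserting the factor $\epsilon$ in the norm of $\phi$ gives the bound $\epsilon^{-1}$.
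\end{proof}

\subsection{Linear problem on $M\setminus S$}

\begin{proposition}\label{prop:right}
For small $\epsilon$, $d\cF(0)$ has a right inverse of norm $\lesssim\epsilon^{-\alpha}$.
\end{proposition}

\begin{proof}
Let $\|e\|\le1$. We solve in three steps.

\emph{Step 1: away from the core.} The untwisted operator $d^7$ has a right inverse $\mathcal G$ with kernel $O(\dist^{-7})$. In the compact case this holds because holonomy $Spin(7)$ implies $b^2_7=0$ \cite[\S10.6]{Jo}, and the bound is invariant under scaling. By Definition \ref{def:pair}(a), the $u$-neighbourhood of $\overline Q$ meets any ball of radius $r\ge u$ in volume $\lesssim u^4r^4$. So $\int_{B_r}\rho^{-2}\lesssim r^6$. Summing over dyadic annuli gives
\[
\int\dist(z,z')^{-7}\rho(z')^{-2}\langle z'\rangle^{-\beta}\,dz'\lesssim\rho(z)^{-1}\langle z\rangle^{-\beta}.
\]
Let $\chi'$ be a cut-off function that vanishes on $\{|y|\le\lambda\}$ and equals $1$ outside $\{|y|\le2\lambda\}$. On its support, $A_0=d+O(\lambda\rho^{-2})$ in the trivialisation above. Thus $b_1=\chi'\mathcal G(\chi'e)$ has $\|b_1\|\lesssim1$. The remainder $e'=e-d^7_{A_0}b_1$ is supported in the tube, and $|e'|\lesssim\lambda\rho^{-3}$.

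\emph{Step 2: the core.} Put $L=\epsilon^{1/2}\ell$. The part of $e'$ in $\{|y|\gtrsim L\}$ has norm $O(\epsilon^{1/2})$, and we discard it. Split the rest by a partition of unity on $Q$ at scale $L$. On each patch, the metric and the connection differ by a relative error $O(\epsilon^{1/2})$ from the model of Section \ref{ss:model}, dilated by $\lambda$. Apply Lemma \ref{lem:model} and cut off the solutions at scale $L$. They satisfy $|b|\lesssim\lambda^{1/2}\rho^{-3/2}$, so the cut-off error has norm
\[
\lesssim\sup_{\rho\lesssim L}(\rho/L)(\lambda/\rho)^{1/2}\lesssim\epsilon^{1/4}.
\]
The tail of $\cc(\zeta)$ beyond $|y|\approx L$ is smaller still. Summing over the patches, we obtain $b_2$ and $\zeta=(\zeta_1,\zeta_2)$ with
\[
\|b_2\|\lesssim1,\qquad\|e'-d^7_{A_0}b_2-\chi\,\cc(\zeta)\|\lesssim\epsilon^{1/4}.
\]
The section $\zeta$ is bounded in $C^\alpha$ at scale $\lambda$. So its $C^\alpha$ norm at scale $\ell$ is $\lesssim\epsilon^{-\alpha}$.

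\emph{Step 3: the fibrewise cokernel.} By Definition \ref{def:pair}(c), solve $\epsilon D\phi=\zeta_1$ and $-\cD X=\zeta_2$. Then $v=(b_1+b_2,X,\phi)$ has $\|v\|\lesssim\epsilon^{-\alpha}$. By Proposition \ref{prop:F}, $\|d\cF(0)v-e\|\lesssim\epsilon^{1/4}+\epsilon^{1-\alpha}$. A Neumann series completes the proof.
\end{proof}

\subsection{The perturbation step}

\begin{theorem}\label{th:glue}
For small $\epsilon$ there is $v$ with $\cF(v)=0$ and $\|v\|\lesssim\epsilon^{2-\alpha}$ for $\beta=3$. The derivative $d\cF(v)$ has a bounded right inverse for $\beta=0$ and for $\beta=3$. The connection $A=\Psi_*(A_\phi+b)$ is gauge equivalent to a smooth $Spin(7)$-instanton on $M\setminus\Psi(S)$.
\end{theorem}

\begin{proof}
The contraction principle applies by Propositions \ref{prop:F} and \ref{prop:right}, since $\epsilon^{-2\alpha}\cdot\epsilon^{-1}\cdot\epsilon^2\to0$. The same estimate shows that $d\cF(v)$ is right invertible for both weights.

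The map $\Psi$ is bi-Lipschitz, and is a $C^{1,\alpha}$ diffeomorphism off $S$. So $A$ and $F_A$ are locally $C^\alpha$, and $\pi_7F_A=0$. On a small ball, the implicit function theorem puts the continuous connection $A$ in Coulomb gauge. The system $d^*A=0$, $d^7A=-\pi_7(A\wedge A)$ is elliptic, so $A$ is smooth in this gauge.
\end{proof}

\section{Examples}\label{s:ex}

\subsection{Admissible instantons with large singular sets}

\begin{proof}[Proof of Theorem \ref{th:main}]
Apply Theorem \ref{th:glue} to the pair of Theorem \ref{th:pair}, and fix $\epsilon$. Rename $\Psi(S)$ and $\Psi(Q)$ as $S$ and $Q$. The properties of $S$ in Theorem \ref{th:pair} are bi-Lipschitz invariant. The bundle is trivial off $\overline Q$, which has finite $\mathcal H^4$-measure.

We have $|F_A|\lesssim\ell^{-2}\langle z\rangle^{-3}$. So the energy is finite, uniformly in $t$. In the original metric it is $O(t^4)$. On $\R^8$ we may dilate $A$ to the same effect. This proves (i). Along $Q$ we have $|F_A|\approx\lambda^{-2}$, and $S\subset\overline Q$. This proves (ii).

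Suppose that $\tr(F_A\wedge F_A)$ is closed. On $\R^8$, test it against $d(\chi_r\Gamma)$, where $\Gamma$ is a primitive of $\Omega$ of linear growth and $\chi_r$ is a cut-off at radius $r$. Letting $r\to\infty$ gives $\int|F_A|^2=0$, which is false. On compact $M$, cut off $A$ to a connection $A'$ which equals $A$ near $\overline Q$ and is trivial outside a coordinate ball. The two Chern--Weil forms differ by the derivative of a smooth form. So $\tr(F_{A'}\wedge F_{A'})$ is closed, and its pairing with $\Omega$ is $\int|F_A|^2>0$. But it is supported in a ball, where $\Omega$ is exact. This is a contradiction.

If $A$ were stationary, the monotonicity formula \cite{Pr,Ti} would give $r^{-4}\int_{B_r}|F_A|^2\le C\int_M|F_A|^2$ for small $r$. Here we use the original metric, and $C$ depends only on $M$. At $r=10t$ the left side is bounded below, while the right side is $O(t^4)$. This is impossible for small $t$, which proves (iii).
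\end{proof}

\subsection{Weak instantons that are singular everywhere}

\begin{proof}[Proof of Theorem \ref{th:weak}]
Call an instanton $A$ on $M\setminus S$ \emph{good} if it has the following properties, where $S$ is compact, $\ell=\dist(\cdot,S)$, and H\"older norms are at scale $\ell$.
\begin{itemize}
\item $|F_A|\lesssim\ell^{-2}$, and $\ell^{-2}$ is locally square-integrable.
\item There is a compact set $\Gamma\supset S$ whose $u$-neighbourhood has volume $O(u^4)$. Off $\Gamma$, the connection is given by a locally $C^\alpha$ one-form of size $O(\dist(\cdot,\Gamma)^{-1})$.
\item The operator $(b,X)\mapsto d_A^7b-\pi_7(\nabla X\cdot F_A)$ has a bounded right inverse on $\{\ell^2e\in C^\alpha\}$. Here $\ell b$, $\ell^2d_Ab$ and $\nabla X$ are measured in $C^\alpha$, and $X$ is a Lipschitz vector field.
\end{itemize}
For a good instanton on compact $M$, both $A$ and $F_A$ are in $L^2$. The identity $F_A=dA+A\wedge A$ holds across $\Gamma$, since cutting off at distance $u$ costs $O(u^2)$.

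The instantons constructed above are good, in the trivialisation of Section \ref{s:glue}. For the third property, use $\beta=0$ in Theorem \ref{th:glue}, and absorb the variation of $\phi$ into $b$. For the one on $\R^8$, which we call $A'$, the right inverse produces vector fields supported in a fixed ball.

We claim that a good instanton $A$ on $M$ can be approximated, with $A$ and $F_A$ converging in $L^2$, by good instantons with unbounded curvature in any given ball. Choose a point of the ball outside $\Gamma$, and take normal coordinates $z$ there. Shrink $A'$ by a factor $t$, and interpolate between the two connection forms at $|z|\approx t^{1/2}$. Let $\ell_t$ be the distance to the union of the two singular sets, and use it to define the norms. On $\{t^{3/4}\le|z|\le t^{1/4}\}$, both connections tend to the trivial one in these scale-invariant norms. So the error tends to zero as $t\to0$.

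To construct a right inverse, split $e$ at $|z|\approx t^{1/2}$. Apply the right inverse for $A'$ to the inner part. Apply that for $A$ to the outer part, after solving near $z=0$ with a local fundamental solution. This gives one-forms of size $O(1/\ell_t)$. Cut them off at $t^{1/4}$ and $t^{3/4}$ respectively, using logarithmic cut-off functions. The error is $O(1/|\log t|)$. Make the outer vector field constant on $\{|z|\le t^{1/4}\}$. This costs $o(1)$, because $\ell_t^2|F_A|\to0$ there. We obtain right inverses that are bounded uniformly in $t$.

The non-linear terms are uniformly bounded as well. So there is an exact solution $(b,X)$, which tends to zero with $t$, and the linearisation at it is right invertible. Its push-forward by $\exp X$ is a good instanton, with unbounded curvature near $z=0$. The first two properties show that the contribution of $\{|z|\lesssim t^{1/2}\}$ to the $L^2$ norms tends to zero. Pull-back by maps tending to the identity in the Lipschitz norm is strongly continuous on $L^2$. This proves the claim.

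Now list a countable basis of balls as $B_1,B_2,\dots$, with each ball occurring infinitely often. At step $j$, use the claim to arrange that $|F|>j$ on a subset of $B_j$ of positive measure. This condition is open in $L^2$. Choose the later steps so small that it persists in the limit, and that the connections and their curvatures converge in $L^2$. The limit satisfies $F_A=dA+A\wedge A$ and $\pi_7F_A=0$. Its curvature is essentially unbounded on every ball.
\end{proof}

\end{document}
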